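# Extensive chaos in noisy random neural networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the transition to chaos predicted by Sompolinsky, Crisanti and Sommers, for their network driven by arbitrarily weak noise. For every gain $g>1$, a large network has order $N$ Lyapunov exponents above a positive level that does not depend on the noise. For $g<1$ all exponents are negative. The exponents are those of the finite network: time tends to infinity first. We also prove a mean-field limit that is uniform in time and in the initial condition at every coupling strength, and we justify exchanging the long-time and large-size limits in the Lyapunov spectrum.

## 1. Introduction

Let $J=J_N$ be an $N\times N$ matrix with independent $\mathcal N(0,1/N)$ entries, and let $B$ be a Brownian motion in $\mathbb R^N$. We study
$$dX_t=(-X_t+J\phi(X_t))\,dt+\sigma\,dB_t,\qquad \sigma>0. \tag{1}$$
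The function $\phi$ acts coordinatewise. It is smooth and bounded, with bounded derivatives. This is the network of Cabana and Touboul [7] with linear leak, centred couplings and no spatial structure. For $\phi=g\tanh$ it is the Sompolinsky–Crisanti–Sommers network [18] with noise.

Put $D_t=\operatorname{diag}\phi'(X_t)$, and define the tangent flow by
$$\partial_tM_{s,t}=(-\mathrm{Id}+JD_t)M_{s,t},\qquad M_{s,s}=\mathrm{Id}.$$
For each $J$, the diffusion (1) is elliptic and positive recurrent, with a unique invariant law $\pi$. Write $s_1\ge s_2\ge\cdots$ for singular values. By the subadditive ergodic theorem, the Lyapunov exponents
$$\lambda_j=\lim_{t\to\infty}t^{-1}\log s_j(M_{0,t})$$
exist almost surely. They depend on neither the starting point nor the Brownian path.

### Previous results

The rigorous mean-field theory of such asymmetric systems treats a fixed time horizon and initial data independent of $J$. Limit theorems are due to Ben Arous and Guionnet [4], Guionnet [12], and Cabana and Touboul [7]. Universality and rates are due to Dembo, Lubetzky and Zeitouni [10], Arnese and Hu [1], and Touboul [19]. Results of this kind do not determine $\pi$ or bound the exponents from below.

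The paper [18] predicted that for $g>1$ the number of positive exponents is proportional to $N$. Schuecker, Goedeke and Helias [17] extended its calculation of the top exponent to noisy networks. Engelken, Wolf and Abbott [11] observed extensivity numerically. Recently Clark [8] and Wang and Dai [21] derived equations for the whole spectrum without noise. Their derivations assume that mean-field theory describes the stationary state and that limits can be exchanged.

Noise has been used to prove positivity of the top exponent in other systems [3, 5]. To my knowledge, even $\lambda_1>0$ has not been proved for the network of [18], with or without noise.

### New results

The matrices $J_N$ may be coupled in any way. Expectations are over the dynamics, with $J$ fixed, unless stated otherwise.

**Theorem 1 (transition to extensive chaos).** *Let $\phi=g\tanh$.*

*(a) For every $g_0>1$ there are $\lambda_*,c_*>0$ with the following property. If $g\ge g_0$ and $0<\sigma\le c_*g$, there is $\kappa=\kappa(g,\sigma)>0$ such that, almost surely for all large $N$,*
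$$\#\{j:\lambda_j\ge\lambda_*\}\ge\kappa N .$$

*(b) Let $0<g<1$ and $\varepsilon>0$. If $\sigma$ is small enough, then almost surely $\lambda_1\le g-1+\varepsilon$ for all large $N$.*

For a bounded kernel $U$ on $\mathbb R^2$, write
$$\mathcal RU(t,s)=\int_{-\infty}^t\int_{-\infty}^s e^{-(t-u)-(s-v)}U(u,v)\,dv\,du,\qquad \Sigma_0(t,s)=\tfrac12e^{-|t-s|}.$$
A *mean-field solution* is a continuous centred Gaussian process $(Z_t)_{t\in\mathbb R}$ whose covariance satisfies
$$\Sigma=\sigma^2\Sigma_0+\mathcal RK,\qquad K(t,s)=\mathbb E\,\phi(Z_t)\phi(Z_s). \tag{2}$$
This is the limit equation of [7], posed on the whole line. Let $\mathcal G$ be the set of laws of these processes.

Let $d$ be the bounded-Lipschitz distance between laws on $C[0,\infty)$, for the usual metric of locally uniform convergence. Put $\hat\mu_t=N^{-1}\sum_i\delta_{X^i_{t+\cdot}}$ and $\|x\|^2=N^{-1}\sum_i x_i^2$.

**Theorem 2 (mean-field limit, uniformly in time).** *For every $\phi$ as above and every $\sigma>0$, almost surely, for all $R$,*
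$$\lim_{L\to\infty}\ \limsup_{N\to\infty}\ \sup_{\|x\|\le R}\ \sup_{t\ge L}\ \mathbb E_x\,d(\hat\mu_t,\mathcal G)=0 .$$
*Also $\mathbb E_\pi d(\hat\mu_0,\mathcal G)\to0$. If $\phi$ is odd, the displayed limit holds with $\|\mathbb E_xX_t\|$ in place of $\mathbb E_xd(\hat\mu_t,\mathcal G)$.*

The starting point may depend on $J$, and $t$ may be arbitrarily large compared with $N$. The last assertion rules out frozen (spin-glass) states at every positive noise level, as predicted for asymmetric spin systems in [9].

For $s\le t$, define $H_U(s,t)=\sum_{n\ge0}H_{U,n}(s,t)$, where
$$H_{U,n}(s,t)=e^{-2(t-s)}\int_{t>u_1>\dots>u_n>s}\ \int_{t>v_1>\dots>v_n>s}\ \prod_{l=1}^nU(u_l,v_l)\,dv\,du .$$
For a mean-field solution put $V(t,s)=\mathbb E\,\phi'(Z_t)\phi'(Z_s)$. The growth rate of $H_V^{1/2}$ is the mean-field exponent studied in [17, 18]. Set
$$\underline\lambda=\liminf_{T\to\infty}\inf_{\mathcal G}\frac{\log H_V(0,T)}{2T},\qquad \overline\lambda=\limsup_{T\to\infty}\sup_{\mathcal G}\frac{\log H_V(0,T)}{2T},$$
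$$\Lambda_k=\sum_{j\le k}\lambda_j,\qquad \Lambda_k(T)=\frac1T\,\mathbb E_\pi\sum_{j\le k}\log s_j(M_{0,T}).$$

**Theorem 3 (exchange of limits).** *Let $\phi=g\tanh$, with any $g,\sigma>0$. Almost surely:*

*(a) For all $T\ge2$,*
$$\limsup_{N\to\infty}\ \max_k\ \frac1N\,|\Lambda_k-\Lambda_k(T)|\le C(g,\sigma)\frac{\log T}{T}.$$

*(b) For every $\varepsilon>0$ there is a deterministic $\kappa>0$ with $\liminf_N\lambda_{\lceil\kappa N\rceil}\ge\underline\lambda-\varepsilon$. For every $\kappa\in(0,1]$, $\limsup_N\lambda_{\lceil\kappa N\rceil}\le\overline\lambda$.*

We do not treat $\sigma=0$. In Theorem 1 the level $\lambda_*$ is independent of $\sigma$, but the fraction $\kappa$ that we obtain is not. We neither prove nor use uniqueness or stationarity of the solutions of (2), and we do not locate the exact phase boundary at fixed noise.

### Outline and notation

Section 3 shows that $\mathbb E_xX_t$ follows a smoothed deterministic network which the noise forces to be stable. A first-moment bound shows that stable orbits have Gaussian statistics. Sections 4 and 5 show that the noise keeps expanding and contracting subspaces transversal, so finite-time growth persists. Section 6 proves $\underline\lambda>0$, and Section 7 treats $g<1$.

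We write $\langle x,y\rangle=N^{-1}\sum x_iy_i$ and $\tau=N^{-1}\operatorname{Tr}$. The symbol $|\cdot|$ denotes the unnormalised Euclidean or Frobenius norm. For matrices, $\|W\|_2=|W|/\sqrt N$ and $\|W\|_4^4=\tau((WW^T)^2)$. Relative entropy is denoted $\mathrm{KL}$, and $o(1)$ refers to $N\to\infty$. Constants $c,C>0$ do not depend on $N$.

## 2. Two tools

**Lemma 4.** *Almost surely the following hold.*

*(a) $\|J\|_{op}\le3$ for large $N$, and $\limsup_N\|J^k\|_{op}\le k+1$ for each $k$.*

*(b) Let $W=J_1D_1\cdots J_nD_n$, with each $J_l\in\{J,J^T\}$, and place the factors on a circle. Uniformly over all diagonal matrices with $\|D_l\|_{op}\le1$,*
$$\tau(W)=\sum_{p}\prod_{F}\tau\Big(\prod_{l\in F}D_l\Big)+o(1).$$
*Here $p$ runs over non-crossing pairings that join each $J$ to a $J^T$, and $F$ runs over the regions cut out by the chords of $p$.*

*(c) Fix $\varepsilon\in(0,1)$. For large $N$, every submatrix $G$ of $J$ or $J^T$ with at least as many rows as columns satisfies, for all matrices $w$,*
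$$\|w\|_2^2\le\varepsilon^{-2}\|Gw\|_2^2+C\varepsilon\|w\|_{op}^2 .$$

*(d) For $k\ge1$ and $\eta>0$ there is a deterministic $\varepsilon>0$ such that, for large $N$, all submatrices of $J^k$ with at most $\varepsilon N$ rows and columns have operator norm at most $\eta$.*

*Proof.* Part (a) is due to Bai and Yin [2]. Below we apply Gaussian concentration to bounded Lipschitz extensions from the set $\{\|J\|_{op}\le3\}$, whose complement has probability at most $e^{-cN}$.

(b) For deterministic $D_l$, Wick's formula gives the stated value for the mean of $\tau(W)$, up to $O(1/N)$ (see [15]). On $\{\|J\|_{op}\le3\}$, $\tau(W)$ is $C/N$-Lipschitz in the standardised entries. A deviation $\varepsilon$ therefore has probability at most $2e^{-c\varepsilon^2N^2}$. The diagonal matrices have an $\varepsilon$-net of size $(C/\varepsilon)^{nN}$ in operator norm, and a union bound finishes the proof. This way of making asymptotic freeness uniform appears in [13].

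(c) It suffices to show that every square submatrix has at most $C\varepsilon N$ singular values in $[0,\varepsilon]$. This is trivial for sizes below $\varepsilon N$. For larger sizes, take a $1/\varepsilon$-Lipschitz function $f$ with $1_{[0,\varepsilon]}\le f\le1_{[0,2\varepsilon]}$. By the quarter-circle law, $\sum_j f(s_j)$ has mean at most $C\varepsilon N$. It is $1/\varepsilon$-Lipschitz in the standardised entries. A deviation $\varepsilon N$ thus has probability at most $e^{-\varepsilon^4N^2/2}$, and there are at most $4^N$ submatrices.

(d) For Euclidean unit vectors $u,v$, Wick's formula shows that $u^TJ^kv$ has second moment $O(1/N)$. By concentration it exceeds $\eta/2$ with probability at most $Ce^{-c(k,\eta)N}$. The pairs of $\varepsilon N$-sparse unit vectors have a $1/4$-net, chosen support by support, of size $e^{C\varepsilon\log(1/\varepsilon)N}$. Take a union bound. ∎

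If $W,W'$ are products of copies of $J$ and bounded diagonal matrices, only the nested pairing can occur in (b). Hence, for bounded diagonal $D$,
$$\tau(DJW)=o(1),\qquad \tau(DJWW'^TJ^T)=\tau(D)\,\tau(WW'^T)+o(1). \tag{3}$$
Iterating
$$M_{r,t}=e^{-(t-r)}\mathrm{Id}+J\int_r^te^{-(t-u)}D_uM_{r,u}\,du \tag{4}$$
gives a uniformly convergent series. So (3) also holds when $W,W'$ contain tangent flows over bounded times, uniformly over all trajectories.

Since $\|J\phi(x)\|\le C$, for a start with $\|x\|\le R$ or from $\pi$ we also have
$$\mathbb E\|X_t\|^2\le C,\qquad \mathbb E\|X_t-X_s\|^2\le C|t-s|\quad(|t-s|\le1). \tag{5}$$

For kernels, $\preceq$ denotes the positive semidefinite order, and products are pointwise. Put $\mathcal L_U\Sigma=\mathcal R(U\Sigma)$. If $U\succeq0$, then $\mathcal L_U$ preserves $\preceq$, by Schur's product theorem.

**Lemma 5.** *Let $U,\Sigma\succeq0$ be bounded kernels. For $n\ge1$, with $C$ depending only on $\|U\|_\infty$,*
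$$\mathcal L_U^{n+1}\Sigma(t,t)\le C\|\Sigma\|_\infty\big(n\,\mathcal L_U^n\Sigma_0(t,t)+e^{-n}\big). \tag{6}$$
*Suppose that $\Delta\succeq\sigma^2\Sigma_0+\mathcal L_U\Delta$ for some bounded $\Delta\succeq0$. Then $\liminf_n\mathcal L_U^n\Sigma(t,t)=0$. In particular, $\Sigma\preceq\mathcal L_U\Sigma$ implies $\Sigma=0$.*

*Proof.* Write $U\Sigma=k_1+k_2$, where $k_1$ is the restriction to $[t-\ell,t]^2$. Cauchy–Schwarz gives
$$\iint f(u)k_1(u,v)f(v)\,du\,dv\le\ell\|U\Sigma\|_\infty\int f^2 ,$$
so $\mathcal Rk_1\preceq\ell\|U\Sigma\|_\infty\Sigma_0$.

A sum of $n+1$ standard exponential variables exceeds $\ell$ with probability at most $2^{n+1}e^{-\ell/2}$. Therefore
$$|\mathcal L_U^n\mathcal Rk_2(t,t)|\le\|U\|_\infty^{n+1}\|\Sigma\|_\infty2^{n+2}e^{-\ell/2}.$$
Taking $\ell=Cn$ proves (6).

Iterating the hypothesis on $\Delta$ gives $\sum_n\mathcal L_U^n\Sigma_0(t,t)<\infty$. Hence $\liminf_n n\,\mathcal L_U^n\Sigma_0(t,t)=0$, and (6) applies. ∎

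We will combine this lemma with two standard inequalities. For a centred Gaussian process $G$ with covariance $\Sigma$, and functions $f_t\in C^1_b$,
$$\Sigma(t,s)\,\mathbb Ef_t'(G_t)\,\mathbb Ef_s'(G_s)\ \preceq\ \operatorname{Cov}(f_t(G_t),f_s(G_s))\ \preceq\ \Sigma(t,s)\,\mathbb E[f_t'(G_t)f_s'(G_s)]. \tag{7}$$
The first is projection onto linear functions of $G$. The second is the Gaussian Poincaré inequality.

## 3. Proof of Theorem 2

### 3.1 Fluctuations due to the noise are Gaussian

Start (1) at a point $x$ and fix a horizon $T$. For an interval $I$, possibly empty, let $\mathbb E^I$ denote conditional expectation given the increments of $B$ in $I$. Put
$$m^I_t=\mathbb E^IX_t,\qquad \Delta^I(t,s)=\mathbb E\langle X_t-m_t^I,X_s-m_s^I\rangle .$$

**Lemma 6.** *Let $f\in C_b^2(\mathbb R^k)$. Uniformly in $x$, $I$ and $\mathbf t\in[0,T]^k$,*
$$\frac1N\sum_i\mathbb E\Big|\mathbb E^If(X^i_{\mathbf t})-\mathbb E_Gf(m^{I,i}_{\mathbf t}+G_{\mathbf t})\Big|=o(1), \tag{8}$$
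*where $G$ is an independent centred Gaussian process with covariance $\Delta^I$. Moreover,*
$$\Delta^\emptyset(t,s)=\sigma^2\!\int_0^{t\wedge s}\!e^{2r-t-s}dr+\int_0^t\!\!\int_0^s\! e^{u+v-t-s}\frac1N\sum_i\operatorname{Cov}(\phi(X_u^i),\phi(X_v^i))\,dv\,du+o(1). \tag{9}$$

*Proof.* We use the Malliavin–Stein method [16]. Let $B'$ be an independent copy of $B$. Let $B^\theta$ have the increments of $B$ on $I$ and those of $\theta B+\sqrt{1-\theta^2}B'$ elsewhere. A superscript $\theta$ marks quantities driven by $B^\theta$. The Gaussian covariance identity reads
$$\operatorname{Cov}^I(\Phi,\Psi)=\int_0^1\mathbb E^I\int_{I^c}\nabla_r\Phi(B)\cdot\nabla_r\Psi(B^\theta)\,dr\,d\theta .$$
Here $\nabla_rX_t=\sigma M_{r,t}1_{r\le t}$. Put $Y=X-m^I$ and
$$\Gamma(t,s)=\sigma^2\int_0^1\int_{[0,t\wedge s]\setminus I}M_{r,t}(M^\theta_{r,s})^T\,dr\,d\theta .$$
The identity gives $\mathbb E\tau(\Gamma)=\Delta^I$ and, for $\psi\in C_b^1$,
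$$\mathbb E^I[Y^i_s\,\psi(Y^i_{\mathbf t})]=\sum_l\mathbb E^I[\partial_l\psi(Y^i_{\mathbf t})\,\Gamma_{ii}(t_l,s)]. \tag{10}$$

By (3) and (4), uniformly over bounded diagonal $D$,
$$\tau\big(DM_{r,t}(M^{\theta}_{r,s})^T\big)=\tau(D)\Big[e^{2r-t-s}+\int_r^t\!\!\int_r^se^{u+v-t-s}\tau\big(D_uM_{r,u}(D_v^\theta M^\theta_{r,v})^T\big)\,dv\,du\Big]+o(1).$$
Take $D=\mathrm{Id}$, integrate in $r$ and $\theta$, and apply the covariance identity to $\phi(X^i_u)$ and $\phi(X^i_v)$. This proves (9).

Next take $D_{ii}=\operatorname{sign}(\Gamma_{ii}-\tau(\Gamma))$. This gives $N^{-1}\sum_i|\Gamma_{ii}-\tau(\Gamma)|=o(1)$.

By Gronwall's lemma, $X_t$, $D_t$ and $M_{r,t}$ are $C$-Lipschitz functions of the noise, from the Cameron–Martin norm to $|\cdot|$. Thus $\tau(\Gamma)$ is $C/\sqrt N$-Lipschitz and has variance $O(1/N)$. It follows that
$$N^{-1}\sum_i\mathbb E|\Gamma_{ii}-\Delta^I|=o(1).$$
Finally, by (10), the derivative in $a\in(0,1)$ of $\mathbb E^If(m^{I,i}_{\mathbf t}+\sqrt a\,Y^i_{\mathbf t}+\sqrt{1-a}\,G_{\mathbf t})$ is bounded by
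$$C\sum_{l,l'}\mathbb E^I|\Gamma_{ii}-\Delta^I|(t_l,t_{l'}).$$
This proves (8). ∎

### 3.2 A volume bound

Let $\phi_v=\phi*\mathcal N(0,v)$. For a continuous function $v(\cdot)\ge0$ and $z\in\mathbb R^N$, consider the smoothed network
$$y_t(z)=e^{-t}z+J\mathsf A_t(z),\qquad \mathsf A_t(z)=\int_0^te^{-(t-u)}\phi_{v(u)}(y_u(z))\,du. \tag{11}$$

A *type* is a pair $\vartheta=(\nu,\Sigma)$, where $\nu$ is a law on $\mathbb R^k$ and $\Sigma$ is a positive semidefinite $k\times k$ matrix. We measure distances between types by the sum of the bounded-Lipschitz and Frobenius distances. The function
$$\mathcal I(\vartheta)=\mathrm{KL}(\nu\,|\,\mathcal N(0,\Sigma))$$
is lower semicontinuous. The type of vectors $a_1,\dots,a_k\in\mathbb R^N$ consists of the empirical law of the rows of $(Ja_1,\dots,Ja_k)$ and the Gram matrix $\langle a_l,a_{l'}\rangle$. It is a Lipschitz function of bounded vectors, uniformly in $N$.

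**Lemma 7.** *Almost surely the following holds for all $v$, all $t_0,\dots,t_k>0$, all $\rho,r>0$ and all $\vartheta$. Let $\mathcal Z$ be the set of $z$ such that $\|y_{t_0}(z)-z\|\le\rho$ and the type of $\mathsf A_{t_1}(z),\dots,\mathsf A_{t_k}(z)$ lies in the ball $\mathsf B(\vartheta,r)$. Then*
$$\limsup_N\frac1N\log\operatorname{Leb}(\mathcal Z)\le\frac12\log(2\pi e)+\log\frac{\rho}{1-e^{-t_0}}-\inf_{\mathsf B(\vartheta,2r)}\mathcal I .$$

This is a Kac–Rice type count (compare [20]) with no determinant.

*Proof.* On $\mathcal Z$ we have $(1-e^{-t_0})\|z\|\le\rho+3\|\phi\|_\infty$. Freeze $\phi_{v(u)}(y_u)$ in (11) on the cells of a grid with $n$ points. By Gronwall's lemma, the error tends to zero with the mesh, uniformly in $N$ and in bounded $z$.

We may therefore slightly enlarge $\rho$ and the ball, take the ball closed, and choose all data from a countable family. By Markov's inequality and Borel–Cantelli, it suffices to bound the mean over $J$ of the volume for one such scheme, on the event $\|J\|_{op}\le3$.

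Fix $z$. The scheme applies $J$ to $n$ vectors, each determined by $z$ and the earlier results. Apply Gram–Schmidt to them, inserting a new orthogonal direction whenever a vector lies in the span of the earlier ones. This gives $e_1,\dots,e_n$, orthonormal for $\langle\cdot,\cdot\rangle$. By successive Gaussian conditioning, as in [6], the vectors $\zeta_j=Je_j$ are independent standard Gaussian vectors. In particular, their joint law does not depend on $z$.

Write $\mathsf A_{t_l}=\sum_j\alpha_{lj}e_j$, where $|\alpha_{l}|\le\|\phi\|_\infty$. The event $z\in\mathcal Z$ implies two things.

1. The empirical law of the rows of $\zeta$ lies in the set $\mathcal C$ of laws $\nu$ on $\mathbb R^n$ for which $(\alpha_*\nu,\alpha\alpha^T)$ is in the closed ball for some $k\times n$ matrix $\alpha$ with rows bounded by $\|\phi\|_\infty$. By compactness, $\mathcal C$ is closed. By the data-processing inequality, $\mathrm{KL}(\nu|\mathcal N(0,\mathrm{Id}))\ge\inf\mathcal I$ on $\mathcal C$.
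2. We have $\|(1-e^{-t_0})z-\sum_j\beta_j\zeta_j\|\le\rho+\varepsilon$ for some $\beta$ in a finite $\varepsilon/3$-net that does not depend on $N$.

Integrate the probability of these two events over $z$, and use Fubini's theorem. The result is at most
$$C\,\mathbb P(\text{empirical law of }\zeta\in\mathcal C)\,\Big(2\pi e\,\frac{(\rho+\varepsilon)^2}{(1-e^{-t_0})^2}\Big)^{N/2}.$$
Sanov's theorem finishes the proof. ∎

### 3.3 Passing to the limit

By (5) and the Markov property, it suffices to prove the assertions of Theorem 2 at $t=L$, for every $R$. This also covers the start from $\pi$.

Suppose that one of them fails. Then there is a sequence $L\to\infty$ and, for each $L$, a sequence of sizes $N$ and points $\|x\|\le R$ along which the relevant quantity stays above a fixed positive number. Shift time so that the process starts at $-L$. Put
$$m^N_t=\mathbb EX_t=e^{-(t+L)}x+JA^N_t,\qquad A_t^N=\mathbb E\Phi_t,\qquad \Phi_t=\int_{-L}^te^{-(t-u)}\phi(X_u)\,du .$$
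Both $\|m_t^N\|$ and $\|\dot m^N_t\|$ are bounded. The kernels $\Delta^I$ are bounded and equicontinuous, by (5).

Take subsequential limits, first in $N$ and then in $L$. The empirical law of the paths $m^{N,i}$ converges to the law $\mu$ of a continuous process $(m_t)_{t\in\mathbb R}$, which is Lipschitz in $L^2(\mu)$. The kernel $\Delta^\emptyset$ converges locally uniformly to a kernel $\Delta$. Let $Y$ be an independent centred Gaussian process with covariance $\Delta$, and put
$$F_t=\phi_{\Delta(t,t)},\qquad a_t=F_t(m_t),\qquad A_t=\int_{-\infty}^te^{-(t-u)}a_u\,du .$$
Lemma 6 gives $\langle A_t^N,A_s^N\rangle\to\mathbb EA_tA_s$ and
$$\Delta=\sigma^2\Sigma_0+\mathcal R\big[\mathbb E\operatorname{Cov}_Y(\phi(m_t+Y_t),\phi(m_s+Y_s))\big]. \tag{12}$$

The empirical law of the paths $X^i$ converges in probability to the law of $m+Y$. Indeed, its mean is tight because the drift is bounded in mean square, and (8) identifies the limit. Its Lipschitz linear statistics have variance $O(1/N)$ for fixed $L$.

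**Step 1: stability.** Let $\Theta(t,s)=\mathbb EF_t'(m_t)F_s'(m_s)$. By (12) and the first inequality in (7),
$$\Delta\succeq\sigma^2\Sigma_0+\mathcal L_\Theta\Delta. \tag{13}$$

**Step 2: an entropy bound.** Let $\gamma$ be the law of the centred Gaussian process with covariance $\mathbb EA_tA_s$. Given any sequence $s_j\to-\infty$, put
$$\omega=\limsup_{j,j'\to\infty}\|A_{s_j}-A_{s_{j'}}\|_{L^2(\mu)} .$$
We claim that for $0<h<1/2$,
$$\mathrm{KL}(\mu|\gamma)\le\log\Big(1+\frac{3\omega}{\sigma\sqrt h}\Big)+C\sqrt h. \tag{14}$$

It suffices to bound $\mathcal I(\vartheta)$ for $\vartheta=(\operatorname{Law}(m_{t_1},\dots,m_{t_k}),(\mathbb EA_{t_l}A_{t_{l'}}))$. Take $\beta<\mathcal I(\vartheta)$, and $r>0$ such that $\mathcal I>\beta$ on $\mathsf B(\vartheta,2r)$. Below, $C'$ may depend on $k$, while $C$ does not.

Let $\varepsilon>0$ be small. From the sequence $(s_j)$ choose a time $t_0$ and $\lceil\varepsilon^{-2}\rceil$ further times $s$, at mutual distance at least 1, such that
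$$\|A_s-A_{t_0}\|_{L^2(\mu)}\le\omega+\varepsilon,\qquad s\le\min_{0\le l\le k}t_l-1-\log(1/\varepsilon).$$
Fix $L$ large. Then, for large $N$, the type of $(A^N_{t_l})_{l\ge1}$ is within $\varepsilon$ of $\vartheta$. Also $\|m^N_s-m^N_{t_0}\|\le3\omega+C\varepsilon$ for each chosen $s$.

The intervals $I=[s,s+h]$ are disjoint, so the operators $\mathbb E^I-\mathbb E$ are mutually orthogonal projections. By Bessel's inequality, one of these intervals satisfies
$$\sum_{l=0}^k\mathbb E\|\mathbb E^I\Phi_{t_l}-A^N_{t_l}\|^2\le C'\varepsilon^2. \tag{15}$$
Along a subsequence this interval is fixed, and $\Delta^I(t,t)$ converges uniformly to a continuous function $v(t)$.

Let $z=m^I_{s+h}$, and run (11) from $z$ at time $s+h$. We have
$$dm_t^I=(-m_t^I+J\,\mathbb E^I\phi(X_t))\,dt+\sigma1_I\,dB_t,\qquad m^I_s=m^N_s. \tag{16}$$
By (8) and Gronwall's lemma, $\|y_t(z)-m_t^I\|\to0$ in probability for $t\ge s+h$. Likewise $\|\mathsf A_{t_l}(z)-\mathbb E^I\Phi_{t_l}\|\le C\varepsilon+o(1)$ in probability.

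The drift in (16) is adapted and bounded in mean square. Hence, by (15) and Markov's inequality, all of the following hold with probability at least $1/2$:
$$\|z-m_s^N\|\le\sigma\sqrt h+Ch,\qquad\|y_{t_0}(z)-m^N_{t_0}\|\le C'\varepsilon,\qquad\max_l\|\mathsf A_{t_l}(z)-A^N_{t_l}\|\le C'\varepsilon .$$
For small $\varepsilon$ we get $\mathbb P(z\in\mathcal Z)\ge1/2$, where $\mathcal Z$ is the set of Lemma 7 with
$$\rho=\sigma\sqrt h+Ch+3\omega+C'\varepsilon .$$

We now bound the volume of $\mathcal Z$ from below. Let $\mathsf n=\mathcal N(m_s^N,\sigma^2h\,\mathrm{Id})$. The relative entropy of a Brownian motion with adapted drift is at most half the expected energy of the drift. So (16) gives $\mathrm{KL}(\operatorname{Law}z\,|\,\mathsf n)\le ChN$, and therefore $\mathsf n(\mathcal Z)\ge\frac14e^{-2ChN}$.

For $a\in(0,1)$, Hölder's inequality gives
$$\mathsf n(\mathcal Z)\le\operatorname{Leb}(\mathcal Z)^a\,(2\pi\sigma^2h)^{-aN/2}(1-a)^{(1-a)N/2}.$$
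Taking $a=\sqrt h$ yields
$$N^{-1}\log\operatorname{Leb}(\mathcal Z)\ge\tfrac12\log(2\pi e\sigma^2h)-C\sqrt h-o(1).$$
Comparison with Lemma 7 gives
$$\beta\le\log\frac{\rho}{(1-\varepsilon)\sigma\sqrt h}+C\sqrt h .$$
Letting $\varepsilon\to0$ proves (14).

**Step 3: recurrence.** Since $\omega\le2\|\phi\|_\infty$ for every sequence, (14) shows that $\mu\ll\gamma$. We use this to find a sequence with $\omega=0$.

By equicontinuity and weak compactness, choose $s_j\to-\infty$ such that, for all $t,s$:

- $a_{s_j+t}$ converges weakly in $L^2(\mu)$ to some $\bar a_t$;
- $\mathbb E(a_{s_j+t}-\bar a_t)(a_{s_j+s}-\bar a_s)$ converges to some $K^\perp(t,s)$;
- $\Delta(s_j+t,s_j+s)$ converges to some $\bar\Delta(t,s)$.

Then $A_{s_j+t}$ converges weakly to some $\bar A_t$, and the Gram kernel of $A_{s_j+t}-\bar A_t$ converges to $\Sigma^\perp=\mathcal RK^\perp$.

The map $A_t\mapsto m_t$ extends to an isometry from the closed span of the $A_t$ in $L^2(\mu)$ into $L^2(\gamma)$. Let $\bar m_t$ be the image of $\bar A_t$. Let $G$ be an independent centred Gaussian process with covariance $\Sigma^\perp$. For bounded continuous $f$,
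$$f(m_{s_j+\mathbf t})\longrightarrow\mathbb E_Gf(\bar m_{\mathbf t}+G_{\mathbf t})\quad\text{weak-* in }L^\infty(\gamma).$$
To see this, test against a bounded continuous function of finitely many coordinates. All variables involved are jointly Gaussian under $\gamma$, and their covariances converge to the required limits. Such test functions are dense in $L^1(\gamma)$.

Since $\mu\ll\gamma$, the same convergence holds weakly in $L^2(\mu)$. With $\bar F_t=\phi_{\bar\Delta(t,t)}$, it follows that
$$\bar a_t=\mathbb E_G\bar F_t(\bar m_t+G_t),\qquad K^\perp(t,s)=\mathbb E_\mu\operatorname{Cov}_G\big(\bar F_t(\bar m_t+G_t),\bar F_s(\bar m_s+G_s)\big).$$
It also follows that $\Theta(s_j+t,s_j+s)$ converges to
$$\bar\Theta(t,s)=\mathbb E_\mu\mathbb E_G\,\bar F'_t(\bar m_t+G_t)\bar F'_s(\bar m_s+G_s).$$
The second inequality in (7) gives $\Sigma^\perp\preceq\mathcal L_{\bar\Theta}\Sigma^\perp$. Passing to the limit in (13) gives $\bar\Delta\succeq\sigma^2\Sigma_0+\mathcal L_{\bar\Theta}\bar\Delta$. By Lemma 5, $\Sigma^\perp=0$. Thus $A_{s_j}$ converges strongly, and $\omega=0$.

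**Step 4: conclusion.** Apply (14) with $\omega=0$ and let $h\to0$. We obtain $\mu=\gamma$. So $m$ is a centred Gaussian process with covariance $\Sigma^m=\mathcal R[\mathbb Ea_ta_s]$. Adding this identity to (12) shows that $m+Y$ solves (2). Its law therefore belongs to $\mathcal G$.

If $\phi$ is odd, then $\mathbb Ea_t=0$, and (7) gives $\Sigma^m\preceq\mathcal L_\Theta\Sigma^m$. By (13) and Lemma 5, $\Sigma^m=0$. Hence $\|A_0^N\|\to0$ and $\|m_0^N\|\to0$.

In both cases we have contradicted the assumed failure. ∎

## 4. The noise creates transversality

From now on $\phi=g\tanh$, and $(X_t)_{t\in\mathbb R}$ is stationary. In Sections 4 and 5, constants depend only on $g$ and $\sigma$.

**Proposition 8.** *Let $P,Q$ be $N\times k$ matrices with orthonormal columns that are measurable functions of $(X_t)_{t\notin(0,1)}$. Let $n_\delta$ be the number of singular values of $W=Q^TM_{0,1}P$ in $[0,\delta]$. There are $C,\alpha>0$ such that, for each $\delta\in(0,1)$,*
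$$\mathbb E\,n_\delta/N\le C\delta^\alpha+o(1),$$
*uniformly in $k,P,Q$.*

*Proof.* Call a nonnegative random variable *small* if its mean satisfies a bound of this form, for some $C,\alpha>0$. We may assume that $\delta$ is close to zero. The free parameters $h,\varepsilon$ below are always chosen as suitable positive powers of $\delta$.

Mean-field solutions have variances in $[\sigma^2/2,\sigma^2/2+g^2]$, and $|\phi''(x)|\ge c\min(|x|,e^{-2|x|})$. By Theorem 2, the expected fraction of indices with $|\phi''(X^i_t)|\le\varepsilon$ is at most $C\varepsilon+o(1)$. Consequently, for random $0\le w_i\le C$,
$$\text{if }\ N^{-1}\textstyle\sum_i\phi''(X_t^i)^2w_i\ \text{ is small, then }\ N^{-1}\sum_iw_i\ \text{ is small.} \tag{17}$$
The same holds with $\phi'$ in place of $\phi''$, because $|\phi''|\le2\phi'$.

Let $u,v$ be the $k\times n_\delta$ matrices of left and right singular vectors of $W$ for the singular values at most $\delta$. Define
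$$p_t=M_{0,t}Pv,\qquad r_t=J^TM_{t,1}^TQu .$$
These matrices have bounded operator norms, and
$$\dot p=-p+JDp,\qquad\dot r=r-J^TDr. \tag{18}$$
Denote their $i$-th rows by $p_t(i)$ and $r_t(i)$.

**Step 1: $p_t$ and $r_t$ live on almost disjoint sets of rows.** Fix $t\in[1/4,3/4]$. Let $\psi$ be the tent function of height 1 on $[t-h,t+h]$. Let $\partial_i$ denote the derivative at $z=0$ under the change of path $X\mapsto X+z\psi e_i$, where $e_i$ is the $i$-th coordinate vector. This change leaves $P$ and $Q$ fixed.

For a bounded functional $\Xi$ with bounded derivative, Girsanov's theorem gives $\mathbb E\,\partial_i\Xi=\mathbb E[\Xi\,\xi_i]$, where
$$\xi_i=\sigma^{-1}\int_0^1\big(\dot\psi_s\,e_i+\psi_s(\mathrm{Id}-JD_s)e_i\big)\cdot dB_s,\qquad\mathbb E\xi_i^2\le C/h. \tag{19}$$
Duhamel's formula gives
$$\partial_iM_{0,1}=\int_0^1\psi_s\,\phi''(X_s^i)\,M_{s,1}Je_ie_i^TM_{0,s}\,ds. \tag{20}$$
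This derivative and the second derivative are integrals of bounded rank-one matrices. So $\partial_iW$ and $\partial_i^2W$ have unnormalised trace norm at most $C$.

Let
$$\hat W=\begin{pmatrix}0&W\\W^T&0\end{pmatrix},\qquad f(x)=\sqrt{x^2+\delta^2},\qquad\Psi=\operatorname{Tr}f(\hat W).$$
Since $|f'|\le1$, we have $|\partial_i\Psi|\le C$. In an eigenbasis of $\hat W$, with eigenvalues $x_a$,
$$\partial_i^2\Psi=\operatorname{Tr}\big(f'(\hat W)\,\partial_i^2\hat W\big)+\sum_{a,b}\frac{f'(x_a)-f'(x_b)}{x_a-x_b}\,(\partial_i\hat W)_{ab}^2 .$$
The quotient is read as $f''(x_a)$ when $x_a=x_b$. All the quotients are nonnegative, and they are at least $1/(3\delta)$ when $x_a,x_b\in[-\delta,\delta]$. Hence
$$\partial_i^2\Psi\ge(3\delta)^{-1}|u^T(\partial_iW)v|^2-C .$$
Applying (19) to $\Xi=\partial_i\Psi$ gives $\mathbb E|u^T(\partial_iW)v|^2\le C\delta h^{-1/2}$.

By (20),
$$u^T(\partial_iW)v=\int\psi_s\,\phi''(X^i_s)\,r_s(i)^Tp_s(i)\,ds .$$
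The rows are bounded and Lipschitz in $s$. Freeze the factors other than $\psi$ at $s=t$, and bound the error by (5). We obtain
$$\frac1N\sum_i\mathbb E\,\phi''(X_t^i)^2|r_t(i)|^2|p_t(i)|^2\le C(\delta h^{-5/2}+h).$$
By (17), the quantity $N^{-1}\sum_i|r_t(i)|^2|p_t(i)|^2$ is small, uniformly in $t$.

**Step 2: the same holds with time derivatives included.** Take a new $h\le1/8$, and let $t_l=1/2+lh$ for $l=0,1,2$. Put
$$\beta_i=\max_l\min\big(|p_{t_l}(i)|,|r_{t_l}(i)|\big),\qquad\eta_i=\int_{t_0}^{t_2}\big(|\dot p_s(i)-\dot p_{t_0}(i)|+|\dot r_s(i)-\dot r_{t_0}(i)|\big)ds .$$
By Step 1 and Cauchy–Schwarz, $N^{-1}\sum\beta_i^2$ is small, with constants independent of $h$. By (5) and (18), $\mathbb E\,N^{-1}\sum\eta_i^2\le Ch^3$.

For each $i$, one of the rows $p(i),r(i)$ has norm at most $\beta_i$ at two of the three times. By Taylor's formula, that row and its derivative at $t_0$ have norm at most $C(\beta_i+\eta_i)/h$. Let $S$ be the set of indices for which that row is $r(i)$.

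From now on all matrices are evaluated at $t_0$, and subscripts select rows and columns. By (18), each of
$$p_{S^c},\qquad(JDp)_{S^c},\qquad r_S,\qquad(J^TDr)_S$$
has small $\|\cdot\|_2^2$. Therefore so do
$$J_{S^c,S}\,(Dp)_S\qquad\text{and}\qquad(J^T)_{S,S^c}\,(Dr)_{S^c}.$$

**Step 3: one of these two blocks is tall.** On the event $|S|\le N/2$, apply Lemma 4(c) to $J_{S^c,S}$. It shows that $\|Dp\|_2^2$ is small on this event. By (17), so is $\|p\|_2^2$. But $\|p\|_2^2\ge c\,n_\delta/N$, because $M_{0,t_0}$ has bounded inverse.

On the event $|S|>N/2$, apply Lemma 4(c) to $(J^T)_{S,S^c}$. In the same way, $\|r\|_2^2$ is small on this event. Another application of Lemma 4(c), to $J^T$, shows that $\|M_{t_0,1}^TQu\|_2^2$ is small there. This quantity is also at least $c\,n_\delta/N$. ∎

## 5. Proof of Theorem 3

**Part (a).** By subadditivity, $\Lambda_k\le\Lambda_k(T)$, and $\Lambda_k(T)\to\Lambda_k$ as $T\to\infty$ at fixed $N$.

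For the lower bound, let $P$ be an orthonormal $k$-frame determined by $(X_t)_{t\le0}$. Let $Q$ consist of the top $k$ right singular vectors of $M_{1,T+1}$. The matrix $Q^TM_{0,1}P$ is bounded below by $\delta$ on a subspace of codimension $n_\delta$. The min–max principle then gives
$$s_j(M_{0,T+1}P)\ge\delta\,s_{j+n_\delta}(M_{1,T+1})\qquad(j\le k-n_\delta).$$
All singular values of these two matrices lie in $[e^{-C(T+1)},e^{C(T+1)}]$. Hence
$$\sum_{j\le k}\log s_j(M_{0,T+1}P)\ge\sum_{j\le k}\log s_j(M_{1,T+1})-k\log(1/\delta)-C(T+1)n_\delta .$$

The left side is the logarithmic volume growth of the plane spanned by $P$. It is additive when a fixed plane is transported through consecutive time blocks of length $T+1$. By stationarity, Proposition 8 applies to every block. Taking expectations and letting the number of blocks tend to infinity, we obtain
$$(T+1)\Lambda_k\ge T\Lambda_k(T)-k\log(1/\delta)-C(T+1)(\delta^\alpha+o(1))N. \tag{21}$$
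The choice $\delta=T^{-1/\alpha}$ proves (a).

**Part (b).** Iterating (4) gives $M_{0,T}=\sum_nM^{(n)}$, where
$$M^{(n)}=e^{-T}\int_{T>u_1>\dots>u_n>0}JD_{u_1}\cdots JD_{u_n}\,du .$$
Put $\hat V(u,v)=\tau(D_uD_v)$ and
$$w(i_1,\dots,i_n)=e^{-T}\int_{T>u_1>\dots>u_n>0}\ \prod_l\phi'(X^{i_l}_{u_l})\,du\ \ge0 .$$
Let $\operatorname{Av}$ denote averaging over indices. Then $\operatorname{Av}w^2=H_{\hat V,n}(0,T)$, and Lemma 4(b) gives
$$\|M_{0,T}\|_2^2=H_{\hat V}(0,T)+o(1). \tag{22}$$
By Theorem 2, with probability tending to one, $H_{\hat V}(0,T)$ is within $o(1)$ of $H_V(0,T)$ for some mean-field solution. Note that $H_V(0,T)\ge e^{-2T}$.

The upper bound in (b) now follows from $k\lambda_k\le\Lambda_k(T)$ and Jensen's inequality:
$$\sum_{j\le k}\log s_j(M_{0,T})\le\frac k2\log\Big(\frac Nk\|M_{0,T}\|_2^2\Big).$$

For the lower bound we need a fourth-moment estimate of Haagerup type (compare [14]). Let $b_0=\frac12\inf_{\mathcal G}\mathbb E\phi'(Z_0)>0$. With probability tending to one, $\tau(D_u)\ge b_0$ for all $u\in[0,T]$. We work on this event.

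In $\tau((M^{(n)}M^{(n)T})^2)$ there are $n+1$ admissible pairings. In the $j$-th, the first $j$ factors $J$ of each copy of $M^{(n)}$ are paired with one neighbouring copy, and the remaining factors with the other. The pairing $j=0$ contributes $(\operatorname{Av}w^2)^2$. For $j\ge1$, split the indices as $(x,i,y)$ with $i=i_j$. The contribution is
$$\operatorname{Av}\,w(x,i,y)\,w(x',i,y)\,w(x',i,y')\,w(x,i,y')\ \le\ \operatorname{Av}_i\big(\operatorname{Av}_{x,y}w(x,i,y)^2\big)^2 .$$
Since $w(x,i,y)\le(g/b_0)\operatorname{Av}_{i'}w(x,i',y)$, this is at most $C(\operatorname{Av}w^2)^2$. Thus
$$\|M^{(n)}\|_4\le C(n+1)^{1/4}H_{\hat V,n}(0,T)^{1/2}+o(1).$$

The terms with $n>CT$ have total operator norm at most $e^{-T}$. Summing the others by Cauchy–Schwarz and using (22), we get
$$\|M_{0,T}\|_4\le CT^{3/4}\|M_{0,T}\|_2$$
for large $N$, with $C$ independent of $T$.

By the Paley–Zygmund inequality, at least $k=\lceil cT^{-3}N\rceil$ singular values of $M_{0,T}$ exceed $\frac12\|M_{0,T}\|_2$. The exceptional events have vanishing probability, and $|\log s_j|\le CT$ always. So, for large $N$,
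$$T\Lambda_k(T)\ge k\Big(\tfrac12\inf_{\mathcal G}\log H_V(0,T)-1\Big).$$
Apply (21) with $\delta=T^{-4/\alpha}$:
$$\liminf_N\frac{\Lambda_k}{k}\ge\inf_{\mathcal G}\frac{\log H_V(0,T)}{2(T+1)}-C\frac{\log T}T .$$
For large $T$ the right side exceeds $\underline\lambda-\varepsilon/2$. All exponents are at most $3g$. Hence a fixed positive fraction of the top $k$ exponents exceed $\underline\lambda-\varepsilon$. ∎

## 6. Proof of Theorem 1(a)

By Theorem 3(b), it suffices to bound $\underline\lambda$ below by a positive constant. In this section $g\ge g_0>1$ and $\sigma\le g$, and constants depend only on $g_0$.

Fix a mean-field solution. Put $q_t=\Sigma(t,t)$, so that $\sigma^2/2\le q_t\le2g^2$, and put $b_t=\mathbb E\phi'(Z_t)$.

We have $\phi'(x)=\int e^{i\omega x}\nu(d\omega)$ for the positive measure $\nu(d\omega)=\frac{g\omega}{2\sinh(\pi\omega/2)}\,d\omega$. For $0\le\theta\le1$ define
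$$V_\theta(t,s)=\iint e^{-(\omega^2q_t+\omega'^2q_s)/2}\cosh\big(\theta\omega\omega'\Sigma(t,s)\big)\,\nu(d\omega)\nu(d\omega'),\qquad U=\int_0^1V_\theta\,d\theta .$$
Then $V_1=V$ and $V_0(t,s)=b_tb_s$. Expanding the hyperbolic cosine shows that these kernels are positive semidefinite. Convexity and monotonicity in $\theta$ give, pointwise,
$$0<V_0\le U\le\tfrac12(V_0+V). \tag{23}$$

Since $\mathbb E\phi(Z_t)=0$, the Gaussian covariance identity gives $K=U\Sigma$. Equation (2) becomes $\Sigma=\sigma^2\Sigma_0+\mathcal L_U\Sigma$. The sequence $\mathcal L_U^n\Sigma(t,t)$ therefore decreases, and by Lemma 5 its limit is zero. Hence
$$\Sigma=\sigma^2\sum_{n\ge0}\mathcal L_U^n\Sigma_0\ge0,\qquad\mathcal L_U^n\Sigma_0(t,t)=\int_0^\infty H_{U,n}(t-s,t)\,ds. \tag{24}$$
The second identity follows from $\Sigma_0(u,v)=\int_{-\infty}^{u\wedge v}e^{2r-u-v}\,dr$.

For any pointwise nonnegative kernel $U$ and $r\le s\le t$,
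$$H_U(r,t)\ge H_U(r,s)\,H_U(s,t). \tag{25}$$
To see this, keep only the configurations with equally many $u_l$ and $v_l$ above $s$.

**Step 1: the variance is of order $g^2$.** With $\xi$ standard Gaussian, we have
$$b_t=g\,\mathbb E\operatorname{sech}^2(\sqrt{q_t}\,\xi)=g\,q_t^{-1/2}\,\mathbb E[\xi\tanh(\sqrt{q_t}\,\xi)].$$
This decreases in $q_t$, and it increases in $g$ when $q_t/g^2$ is fixed. So there are $c_1>0$ and $b_*>1$ such that $q_t\le c_1g^2$ implies $b_t\ge b_*$.

By (23)–(25), for $s\le t$,
$$q_t\ge q_s\,H_{V_0}(s,t),\qquad H_{V_0}(s,t)=e^{-2(t-s)}\sum_n\frac{\ell^{2n}}{n!^2},\qquad\ell=\int_s^tb_u\,du. \tag{26}$$
Suppose that $q\le c_1g^2$ on $[s,t]$. Then $\ell\ge b_*(t-s)$, so $H_{V_0}(s,t)$ is bounded below and tends to infinity with $t-s$. Because $q\ge\sigma^2/2$, such an interval cannot extend to $-\infty$. Applying (26) from its left endpoint gives $q_t\ge cg^2$ for all $t$.

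It follows that $\underline b\le b_t\le C$ for a constant $\underline b>0$. Also $U\le C$, since $U\succeq0$ and $U(t,t)\le g^2/q_t$.

As $K\ge0$, equation (2) gives $\Sigma(t,s)\ge e^{-(t-s)}q_s$ for $t\ge s$. Restricting the integral to $|\omega|\le1/g$ gives $\int\omega^2e^{-\omega^2q_t/2}\,d\nu\ge cg^{-2}$. Using $\cosh x\ge1+x^2/2$, we find a constant $\delta>0$ such that
$$V(t,s)\ge V_0(t,s)\,(1+\delta1_{|t-s|\le1}). \tag{27}$$

**Step 2: $H_V$ grows exponentially faster than $H_U$.** We use the fact that every potential well in one dimension has a bound state. Let $w=1+\delta1_{[-\underline b,\underline b]}$.

Consider $-\partial^2-w$ on $[-a,a]$ with Dirichlet conditions. For the test function $\cos(\pi x/2a)$, the kinetic term costs $O(a^{-2})$ and the well gains order $a^{-1}$. So for large $a$ the lowest eigenvalue is $-\rho^2$ with $\rho>1$. Let $\chi\ge0$ be the ground state, extended by zero. Then $\rho^2\chi-\chi''\le w\chi$ in the sense of measures on $\mathbb R$.

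The function $\Phi(x,y)=e^{\rho(x+y)}\chi(x-y)$ thus satisfies $\partial_x\partial_y\Phi\le w(x-y)\Phi$. It is bounded on the two positive half-axes. Integrating and iterating gives $\Phi\le Cf$, where $f$ solves
$$f(x,y)=1+\int_0^x\!\!\int_0^yw(x'-y')f(x',y')\,dy'dx' .$$

In the definition of $H_V(s,t)$, change time by $u\mapsto\int_s^ub$. By (27),
$$e^{2(t-s)}H_V(s,t)\ge f(\ell,\ell)\ge c\,e^{2\rho\ell}.$$
By (26), $e^{2(t-s)}H_{V_0}(s,t)\le e^{2\ell}$. Therefore
$$H_{V_0}(s,t)\le Ce^{-2(\rho-1)\underline b(t-s)}H_V(s,t).$$

The ratio $x=U/V_0$ lies in a fixed interval $[1,C]$. On this interval $2x-1\ge x^p$ for some constant $p>1$. So (23) gives $U\le V^{1/p}V_0^{1-1/p}$. Hölder's inequality now yields, for a constant $\eta>0$,
$$H_U(s,t)\le H_V(s,t)^{1/p}H_{V_0}(s,t)^{1-1/p}\le Ce^{-\eta(t-s)}H_V(s,t). \tag{28}$$

**Step 3: $H_U$ cannot decay quickly.** Iterate $\Sigma=\sigma^2\Sigma_0+\mathcal L_U\Sigma$ and apply (6):
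$$cg^2\le q_t\le\sigma^2C^n+Cg^2\big(n\,\mathcal L_U^n\Sigma_0(t,t)+e^{-n}\big).$$
If $n$ is large and $\sigma/g\le c_*(n)$, then (24) gives
$$\int_0^\infty H_{U,n}(t-s,t)\,ds\ge c/n .$$

We have $H_{U,n}(t-s,t)\le e^{-2s}(Cs)^{2n}/n!^2$. For suitable constants $c',C'$, the part of the integral outside $[c'n,C'n]$ is therefore $O(e^{-n})$. Hence some $s\in[c'n,C'n]$ satisfies $H_U(t-s,t)\ge c/n^2$.

Fix $n$ large, depending only on $g_0$, and set $c_*=\min(1,c_*(n))$. By (28), for every $t$ there is $s\in[c'n,C'n]$ with
$$H_V(t-s,t)\ge c\,n^{-2}e^{\eta s}\ge e^{\eta s/2}.$$
Tile $[0,T]$ backwards from $T$ with such intervals. The remainder has length at most $C'n$, and $H_V\ge e^{-2C'n}$ on it. By (25), $H_V(0,T)\ge c\,e^{\eta T/2}$ for every mean-field solution.

Thus $\underline\lambda\ge\eta/4$. Theorem 1(a) follows with $\lambda_*=\eta/8$. ∎

## 7. Proof of Theorem 1(b)

Let $g<1$. Since $|\phi(x)|\le g|x|$, equation (2) gives $\sup_tq_t\le\sigma^2/2+g^2\sup_tq_t$. Put $\tilde D_t=g\,\mathrm{Id}-D_t\ge0$. By Theorem 2,
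$$\mathbb E\,\tau(\tilde D_t)\le\frac{\sigma^2}{2(1-g^2)}+o(1). \tag{29}$$

Let $G_t=e^{t(gJ-\mathrm{Id})}$. Lemma 4(a) gives $\|G_t\|_{op}\le(1+t)e^{(g-1)t}+o(1)$, uniformly on bounded time intervals. Applying Duhamel's formula twice,
$$M_{0,T}=G_T-\int_0^TG_{T-u}J\tilde D_uG_u\,du+\iint_{0<u<s<T}M_{s,T}J\,\big(\tilde D_sG_{s-u}J\tilde D_u\big)\,G_u\,du\,ds .$$
The first two terms have operator norm at most $C(1+T)^3e^{(g-1)T}+o(1)$, with $C$ independent of $\sigma$.

For the third term, fix $\eta>0$. The matrix $\tilde D_s$ is the sum of a matrix of norm at most $\eta$ and a bounded diagonal matrix supported on at most $N\tau(\tilde D_s)/\eta$ coordinates. The matrix $G_{s-u}J$ is a uniformly convergent power series in $J$ with no constant term. By (29) and Lemma 4(d), the expected norm of the third term tends to zero as $N\to\infty$ and then $\sigma\to0$, at fixed $T$.

Finally, $\lambda_1\le T^{-1}\log\mathbb E\|M_{0,T}\|_{op}$. Choosing $T$ large and then $\sigma$ small proves the claim. ∎
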